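# Non-motivic symmetries of cyclotomic associators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Enriquez's cyclotomic Grothendieck–Teichmüller group is strictly larger than the image of the motivic Galois group at every sufficiently large prime level $p\equiv1\pmod 4$. The extra symmetries have weight five and come from automorphic cohomology of $GL_5(\mathbb Z)$. Hence the associator relations do not generate all relations among cyclotomic multiple zeta values, and Goncharov's conjecture on the diagonal Galois Lie algebra is false. A main step is to prove that the modular complex of rank five resolves the Steinberg module.

## 1. Introduction

Enriquez [En] defined cyclotomic associators of level $N$. They form a torsor under a cyclotomic Grothendieck–Teichmüller group, which Calaque and Gonzalez [CG] described by automorphisms of a moperad of chord diagrams. The Lie algebra $\mathfrak{grtm}_{(\bar1,1)}(N)$ of its unipotent radical has a subalgebra $\mathfrak{grtmd}_{(\bar1,1)}(N)$ cut out by distribution relations. The two agree when $N$ is prime [EF].

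The motivic Lie algebra of mixed Tate motives over $\mathbb Z[\mu_N,1/N]$ maps to $\mathfrak{grtmd}_{(\bar1,1)}(N)$. The basic question of the subject is whether this map is onto ([EF, end of §2], [Hi, Problem 2]). The following was known.

* For $N=1$ the map is injective by Brown [Br]. Surjectivity, which completes the Deligne–Drinfeld conjecture, was proved by OpenAI in 2026 [OA, Wi].
* For $N=2$ surjectivity was proved by Hirose [Hi].
* For prime $N$, Goncharov conjectured that the "weight = depth" part of the Galois image is cut out by double shuffle and distribution relations [G2, Conjecture 1.3]. He proved this in weights at most three.
* At some composite levels, such as $N=4$, Zhao [Zh] found relations that do not follow from double shuffle and distribution relations. To my knowledge none was known at a prime level.

Let $p$ be an odd prime. Write $\mathfrak g=\bigoplus_w\mathfrak g_w$ for $\mathfrak{grtm}_{(\bar1,1)}(p,\mathbb Q)$, graded by weight, and $\mathfrak m\subset\mathfrak g$ for the motivic image. An element of $\mathfrak g$ is a pair $(\varphi,\psi)$. Here $\psi$ is a Lie polynomial in letters $X$ and $Y_a$ $(a\in\mathbb F_p)$, and $\varphi\in\mathfrak{grt}_1$ is determined by $\psi$. The Lie algebra $\mathfrak m$ is generated by $(p-1)/2$ elements in each weight [DG].

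**Theorem A.** *Let $p\to\infty$ through primes $p\equiv1\pmod4$. The elements $(0,\psi)\in\mathfrak g_5$ with $\psi$ independent of $X$ span a subspace of $\mathfrak g/[\mathfrak g,\mathfrak g]$ of dimension at least $p^2/5760-o(p^2)$. In particular*
$$\dim\mathfrak g_5-\dim\mathfrak m_5\ \ge\ \frac{p^2}{5760}-o(p^2).$$

**Corollary B.** *For every sufficiently large prime $p\equiv1\pmod 4$:*

1. *The cyclotomic Grothendieck–Teichmüller group of level $p$ has non-motivic unipotent elements that map to the identity of Drinfeld's group.*
2. *The level $p$ multiple zeta values and $2\pi i$ satisfy polynomial relations over $\mathbb Q$ that do not follow from the associator, double shuffle and distribution relations.*
3. *Goncharov's conjecture [G2, Conjecture 1.3] fails in weight five.*

The construction rests on the following theorem, which Goncharov proved in ranks at most four. The complex is defined in §2.

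**Theorem C.** *For $n\le5$, the reduced modular complex $\Lambda^\bullet C(\mathbb Z^n)$ has cohomology only in degree $n$. There it is the rational Steinberg module $\mathrm{St}_n$.*

We prove Theorem C in §3. In §4 we obtain elements of $\mathfrak g$ from the modular complex. In §5 we compare the indecomposable ones with $H^6$ of $SL_5(\mathbb Z)$, and in §6 we bound this cohomology from below by a Lefschetz number.

The proof gives no explicit bound on $p$, and it does not treat $p\equiv3\pmod4$. Coefficients are rational, except in §6, where they are complex.

## 2. The modular complex

### 2.1. Definition

A *simplex* of a lattice $W$ of rank $n\ge1$ is a tuple $(x_0,\dots,x_n)$, taken up to translation, such that $x_1-x_0,\dots,x_n-x_0$ is a basis of $W$. Its *edges* are $u_i=x_i-x_{i-1}$, with indices mod $n+1$. Let $M(W)$ be spanned by symbols $[x_0,\dots,x_n]$, subject to the following relations for $0<k<n$.

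* **(R0)** $[x_0,\dots,x_n]=[x_1,\dots,x_n,x_0]=[-x_0,\dots,-x_n]$.
* **(R1)** The sum over shuffles of $(x_1,\dots,x_k)$ with $(x_{k+1},\dots,x_n)$, keeping $x_0$ fixed, is zero.
* **(R2)** The sum over shuffles of $(u_1,\dots,u_k)$ with $(u_{k+1},\dots,u_n)$, keeping $u_0$ fixed, is zero.

Fix a lattice $L$. A *graded space* is a family $V(W)$ indexed by the direct summands $W$ of $L$, with tensor product
$$(V\otimes V')(W)=\bigoplus_{W=W'\oplus W''}V(W')\otimes V'(W'').$$
Goncharov [G1] showed that $M$ is a Lie coalgebra under
$$\delta[x_0,\dots,x_n]=\sum_{\rm cyclic}\ \sum_{k=1}^{n-1}[x_0,x_1,\dots,x_k]\wedge[x_0,x_{k+1},\dots,x_n].$$
Its cochain complex $\Lambda^\bullet M$ is the *modular complex*.

**Theorem 2.1** (Goncharov; [G1] for $n\le3$, and [G2, §2], [G3] for $n=4$). *For $2\le n\le4$, the complex $\Lambda^\bullet M(\mathbb Z^n)$ is quasi-isomorphic to the truncated Voronoi complex, and so is exact outside degree $n$. In particular, $\delta$ is injective on $M(\mathbb Z^n)$.*

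We mostly work with duals. There, sums become products, tensor products are completed, and spans are closed spans. A product or bracket is formed only when the degrees of the factors have a direct sum that is a summand of $L$. This category is semisimple, $\mathbb Q$-linear and symmetric monoidal, and our Lie algebras vanish in degree $0$. So the Poincaré–Birkhoff–Witt theorem (PBW), Shapiro's lemma and the Hochschild–Serre spectral sequence hold with their usual proofs.

The Lie algebra $M^*$ consists of functions on simplices. For primitive $v$, let $\varepsilon_v=\varepsilon_{-v}\in M(\mathbb Zv)^*$ take the value $1$ on $[0,v]$. Let $\mathfrak c\subset M^*$ be the Lie subalgebra generated by the $\varepsilon_v$, and let $C$ be the quotient of $M$ dual to $\mathfrak c$. We call $\Lambda^\bullet C$ the *reduced modular complex*. By Theorem 2.1,
$$C=M\quad\text{in ranks at most }4.\tag{1}$$

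Introduce noncommuting letters $e_x$ $(x\in L)$. For $\psi\in\mathfrak c(W)$ put
$$\psi_x=\sum\psi(x,x_1,\dots,x_n)\,e_{x_1}\cdots e_{x_n}.$$
This is a Lie element by (R1). Let $D_\psi$ be the derivation with $D_\psi e_x=[e_x,\psi_x]$. Dualizing $\delta$ gives the Ihara bracket:
$$\{\psi,\psi'\}_x=D_\psi\psi'_x-D_{\psi'}\psi_x+[\psi_x,\psi'_x],\qquad D_{\{\psi,\psi'\}}=[D_\psi,D_{\psi'}].\tag{2}$$

### 2.2. A universal pentagon identity

For distinct letters $\alpha,\beta$, let $t(\alpha,\beta)$ be the derivation that sends $\alpha\mapsto[\alpha,\beta]$ and $\beta\mapsto[\beta,\alpha]$, and kills all other letters. These derivations satisfy the infinitesimal braid relations.

Take a second family of letters $f_x$, and put $t_w=\sum_xt(e_x,f_{x+w})$. Let $D^e_\psi$ and $D^f_\psi$ act as $D_\psi$ on one family and kill the other. Let $D_\psi^{e+f}$ send each letter $\alpha\in\{e_x,f_x\}$ to $[\alpha,\psi_x(e+f)]$. For a polynomial $\gamma$ in the $e_w$, write $\gamma(t)$ for the result of substituting $t_w$ for $e_w$.

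**Lemma 2.2.** *For $\psi\in\mathfrak c$, we have $D_\psi^{e+f}=D^e_\psi+D^f_\psi+\psi_0(t)$.*

*Proof.* Put $E_\psi=D^e_\psi+D^f_\psi$, and let $v,w$ be part of a basis of $L$. Fix $\alpha=e_x$ and $\beta=f_{x+w}$. The terms of $E_{\varepsilon_v}+t_{w+v}+t_{w-v}$ that involve $\alpha$ or $\beta$ add up to
$$\sum_\eta\bigl(t(\alpha,\eta)+t(\beta,\eta)\bigr),\qquad \eta\in\{e_{x\pm v},f_{x+w\pm v}\}.$$
This commutes with $t(\alpha,\beta)$. Hence $[E_{\varepsilon_v},t_w]=[t_w,t_{w+v}+t_{w-v}]$.

It follows that $[E_\psi,\gamma(t)]=(D_\psi\gamma)(t)$ for $\psi=\varepsilon_v$, and therefore for all $\psi\in\mathfrak c$. By (2), both sides of the lemma are then Lie homomorphisms in $\psi$. They agree on each $\varepsilon_v$. ∎

We record this coefficient by coefficient. Colour $0,\dots,n$ by $e$ and $f$, using both colours. Let $\tau$ run over the spanning trees on $\{0,\dots,n\}$ whose edges are ordered and join opposite colours. If the $i$-th edge of $\tau$ joins $a$ of colour $e$ to $b$ of colour $f$, put $w_i(\tau)=x_b-x_a$.

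Apply Lemma 2.2 to the $j$-th letter of the coloured word with indices $x_0,\dots,x_n$, and take the coefficient of that word. This gives
$$\sum_\tau c_{\tau,j}\,[0,w_1(\tau),\dots,w_n(\tau)]=(\delta_{j0}-\delta_{jn})[x_0,\dots,x_n]\quad\text{in }C.\tag{3}$$
The integer $c_{\tau,j}$ counts, with signs, the ways to grow the word from its $j$-th letter along $\tau$. It depends only on $\tau$, $j$ and the colouring.

## 3. Proof of Theorem C

The top cohomology of $\Lambda^\bullet C(\mathbb Z^n)$ is spanned by bases of $\mathbb Z^n$, modulo sign changes, antisymmetry and the three-term relation. This is Bykovskii's presentation of $\mathrm{St}_n$ [By, CP].

Call a graded Lie algebra *pure* if its homology $H_j$ vanishes in degree $W$ whenever $j\ne\operatorname{rk}W$. It remains to show that $\mathfrak c$ is pure for $\operatorname{rk}L\le5$. We use induction on the rank and a height filtration, in the spirit of Bass–Tate and of [CP].

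Fix a surjection $h:L\to\mathbb Z$. The *width* of a simplex is $\max h(x_i)-\min h(x_i)$. Let $\mathfrak c_R$ be the quotient Lie algebra of $\mathfrak c$ obtained by restricting functions to simplices of width at most $R$. The coalgebra $C$ is the increasing union of the corresponding subcoalgebras, so it suffices to show that each $\mathfrak c_R$ is pure.

The algebra $\mathfrak c_0$ is the algebra $\mathfrak c$ of $\ker h$, which is pure by induction. Let $R\ge1$, and put
$$\mathfrak a=\mathfrak c_{R-1},\qquad\mathfrak b=\mathfrak c_R,\qquad\mathfrak n=\ker(\mathfrak b\to\mathfrak a).$$
Assume that $\mathfrak a$ is pure.

Call a primitive vector $v$ with $h(v)=R$ a *top vector*. For a graded space $V$ and a summand $\overline W$ of $L/\mathbb Zv$, put $V^v(\overline W)=\prod_WV(W)$, where $W$ runs over the summands of $L$ mapping isomorphically onto $\overline W$. The functor $V\mapsto V^v$ preserves tensor products.

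Let $\mathfrak c^{(v)}$ be the algebra $\mathfrak c$ of $L/\mathbb Zv$. Pullback of functions is a Lie homomorphism
$$\iota:\mathfrak c^{(v)}\to\mathfrak b^v,\qquad \varepsilon_{\bar w}\mapsto\sum_k\varepsilon_{w+kv}.$$
Its composite with $\mathfrak b^v\to\mathfrak a^v$ is injective, because every simplex has a lift with heights in $[0,R)$.

Let $F$ be the free Lie algebra on the letters $e_w$ with $w$ primitive and $0<h(w)\le R$. Let $T=U(F)$, with augmentation ideal $T^+$. For the rest of this section, all other letters are set to zero.

For $\psi\in\mathfrak b$, the expressions $\psi_0$, $\psi_v$ and $D_\psi$ are then well defined. A simplex with heights in $(0,R]$ has width less than $R$. Therefore
$$D_\xi=0\quad\text{and}\quad\xi_v=0\qquad\text{for }\xi\in\mathfrak n.\tag{4}$$

The next lemma is the only place where the bound on the rank is used.

**Lemma 3.1.** *If $\psi\in\mathfrak b^v$ satisfies $\psi_0=\psi_v$, then $\psi\in\iota(\mathfrak c^{(v)})$.*

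*Proof.* Let $\psi$ have degree $\overline W$, of rank $k\le4$. It is a function on the lifts of width at most $R$ of simplices of $\overline W$. It satisfies every relation of $C$ whose terms all have width at most $R$.

*The value of $\psi$ is independent of the lift.* Take a lift of positive width. Colour its lowest vertices $e$ and the others $f$. In (3), every $w_i(\tau)$ then has height in $(0,R]$. Adding $v$ to all the lowest vertices replaces $[0,w_1,\dots,w_k]$ by $[v,w_1,\dots,w_k]$. By hypothesis, this does not change the value of $\psi$.

This move turns a lift of width $R$ into one of smaller width. It also permutes the lifts of width less than $R$ cyclically, up to translation. So $\psi$ is the pullback of a function $\bar\psi$, which satisfies (R0) and (R1). By (1), it remains to check (R2).

*Shuffles with one letter.* Such a relation is the sum over all insertions of an edge $u_0$ into a cyclic word $(u_1,\dots,u_k)$. We show that it has a lift in which all terms have width at most $R$.

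A lift amounts to real numbers $\theta_i\equiv h(u_i)/R\pmod1$ with sum zero. We need $|\sum_{i\in S}\theta_i|\le1$ for every cyclic interval $S$ in every term.

Let $r_i\in[0,1)$ represent $h(u_i)/R$, and put $m=\sum r_i\in\mathbb Z$. There are at most five edges, so after negating all of them if necessary, we have $m\le2$. We obtain the $\theta_i$ by subtracting $1$ from $m$ of the $r_i$. If $m\le1$, any choice works.

Let $m=2$, and let $i,j$ be the chosen indices. The condition is automatic if $S$ contains exactly one of them. By passing to complements, it suffices to have $\sum_{l\in S}r_l\le1$ whenever $S$ contains neither.

* If some pair has $r_i+r_j\ge1$, choose that pair.
* Otherwise all pair sums are less than $1$, which forces $k=4$. Choose $u_1$ and $u_3$. They are adjacent in no term, so an interval avoiding both has at most two elements.

*The remaining shuffle.* Only the shuffle product of $ab$ and $cd$, for $k=4$, is left. Modulo shuffles with one letter, it equals the shuffle product of $ba$ and $dc$, which is its reversal. By (R0) and (R1), reversing four edges changes the sign of $\bar\psi$. So $\bar\psi$ kills this shuffle too. ∎

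**Lemma 3.2.** *The map $\pi:\mathfrak n\to F$, $\xi\mapsto\xi_0$, is an injective Lie homomorphism, and $H_j(\mathfrak n)=0$ for $j\ge2$.*

*Proof.* It is a homomorphism by (2) and (4). Relation (3), with the lowest vertices coloured $e$, shows that $\xi_0$ determines $\xi$.

The trivial $T$-module has a free resolution of length one. By PBW, $T$ is free over $U(\mathfrak n)$. This gives the vanishing. ∎

For a top vector $v$, put
$$P_v=U(\mathfrak a^v)\otimes_{U(\mathfrak c^{(v)})}\mathbb Q.$$
Regard it as an $\mathfrak a$-module by placing $P_v(\overline W)$ in the degree of the preimage of $\overline W$ in $L$.

**Lemma 3.3.** *Sending $1\in P_v$ to $\varepsilon_v$ gives an isomorphism $\prod_vP_v\cong H_1(\mathfrak n)$.*

*Proof. The map is defined.* Evaluating on triangles gives $\{\varepsilon_v,\sum_k\varepsilon_{w+kv}\}=0$. So the generators of $\mathfrak c^{(v)}$ kill the class of $\varepsilon_v$.

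*It is surjective.* Let $I\subset\mathfrak n$ be the ideal of $\mathfrak b$ generated by the $\varepsilon_v$ for top vectors $v$. We must show that $I=\mathfrak n$. This is clear in rank one.

A triangle of width $R$ has edges $\pm v,\pm w,\pm(v-w)$ with $v$ top and $0<h(w)\le R$. Its signed indicator function is $\pm\{\varepsilon_v,\varepsilon_w\}$ in $\mathfrak b$, because the triangle with edges $\pm v,\pm w,\pm(v+w)$ is too wide. So $I=\mathfrak n$ in rank two.

By the five-term exact sequence for $\mathfrak b/I\to\mathfrak a$, the space of ideal generators of $\mathfrak n/I$ is a quotient of $H_2(\mathfrak a)$. This lies in rank two by purity. Hence $I=\mathfrak n$.

*It is injective.* By (2), the formula
$$\rho_v(\psi)\gamma=D_\psi\gamma+\psi_0\gamma-\gamma\psi_v$$
defines an action of $\mathfrak b^v$ on $T^v$. It acts by coderivations, since the $\psi_x$ are Lie elements. We claim that for $u\in U(\mathfrak b^v)$,
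$$\pi(u\cdot\varepsilon_v)\equiv(\rho_v(u)1)\,e_v\pmod{\pi(\mathfrak n)T^+}.\tag{5}$$
This holds for $u=1$. By (2) and (4),
$$\pi\{\psi,\xi\}=(D_\psi+\psi_0)\,\pi\xi-(\pi\xi)\,\psi_0.$$
In particular, the operator $D_\psi+\psi_0$ preserves $\pi(\mathfrak n)T^+$. So if $\pi\xi\equiv\gamma e_v$, then
$$\pi\{\psi,\xi\}\equiv(D_\psi+\psi_0)(\gamma e_v)=(\rho_v(\psi)\gamma)\,e_v+\gamma e_v\psi_v.$$
The last term lies in $\pi(\mathfrak n)T^+$, because $\gamma e_v\in\pi(\mathfrak n)T$. This proves (5) by induction.

Put $\overline T=T/\pi(\mathfrak n)T$. Sorting words by their last letter, we see that $\pi$ induces a map
$$H_1(\mathfrak n)\longrightarrow T^+/\pi(\mathfrak n)T^+=\prod_w\overline T\,e_w.$$
By (5), each $P_v$ maps into its own factor, through the coalgebra map
$$P_v\to\overline T{}^v,\qquad u\mapsto\rho_v(u)1.$$
A map from a connected coalgebra is injective if it is injective on primitives. By PBW, the primitives of $P_v$ are $\mathfrak a^v/\mathfrak c^{(v)}$, and $F\cap\pi(\mathfrak n)T=\pi(\mathfrak n)$.

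Suppose that $\psi\in\mathfrak b^v$ represents a primitive in the kernel. Then $\psi_0-\psi_v=\xi_0$ for some $\xi\in\mathfrak n^v$. By (4), Lemma 3.1 applies to $\psi-\xi$. So the primitive is zero. ∎

By Lemma 3.2, the Hochschild–Serre spectral sequence of $\mathfrak n\subset\mathfrak b$ has two rows. The first is $H_j(\mathfrak a)$, which lies in rank $j$. By Lemma 3.3 and Shapiro's lemma, the second is
$$H_j(\mathfrak a,H_1(\mathfrak n))=\prod_vH_j(\mathfrak c^{(v)}).$$
By induction on the rank, this lies in degrees $W\ni v$ of rank $j+1$. Thus $\mathfrak b$ is pure, and Theorem C follows. ∎

## 4. From the modular complex to $\mathfrak g$

### 4.1. The defining equations

We follow [EF, §2]. Put $Z=-X-\sum Y_a$. Let $\psi_a$ be obtained from $\psi$ by $Y_i\mapsto Y_{a+i}$. Let $\psi^*$ be obtained by $X\mapsto Z$ and $Y_i\mapsto Y_{-i}$.

A pair $(\varphi,\psi)$ with $\varphi\in\mathfrak{grt}_1$ lies in $\mathfrak g$ when the coefficient of $Y_0$ in $\psi$ vanishes and
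$$\psi^{1,2,34}+\psi^{12,3,4}=\varphi^{2,3,4}+\psi^{1,23,4}+\psi^{1,2,3},\tag{6}$$
$$\psi-\psi^*=(\psi-\psi^*)_1,\qquad\sum_a[\psi_a,Y_a]+[\psi-\psi^*,Z]=0.\tag{7}$$
Equation (6), the mixed pentagon, is taken in the cyclotomic infinitesimal braid algebra $\mathfrak t_{4,p}$. It forces the coefficient of $X$ to vanish. Up to an overall sign, the bracket of $\mathfrak g$ is (2), with $D_\psi X=0$ and $D_\psi Y_a=[Y_a,\psi_a]$.

The *depth* is the degree in the $Y_a$. Let $\bar{\mathfrak g}=\bigoplus\bar{\mathfrak g}_{w,d}$ be the Lie algebra of lowest-depth terms of elements of $\mathfrak g$, graded by weight $w$ and depth $d$. The group $\Delta=\mathbb F_p^\times$ acts on $\mathfrak g$ and $\bar{\mathfrak g}$ by multiplying indices.

### 4.2. The dihedral Lie algebra

For a lattice $L$ of rank $d$, put
$$N_k(L)=\mathbb Q[\operatorname{Hom}(L,\mathbb F_p)]\otimes\operatorname{Sym}^kL_{\mathbb Q},\qquad
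\mathfrak d_{w,d}=\Bigl(\bigl(C(L)\otimes N_{w-d}(L)\bigr)_{GL(L)}\Bigr)^*.$$
Since $N_\bullet(L'\oplus L'')=N_\bullet(L')\otimes N_\bullet(L'')$, the cobracket makes $\mathfrak d$ a bigraded Lie algebra. Its cochain complex in bidegree $(w,d)$ is
$$\bigl(\Lambda^\bullet C(L)\otimes N_{w-d}(L)\bigr)_{GL(L)}.\tag{8}$$
This is Goncharov's construction [G1, G2], with $C$ in place of $M$ and without distribution relations.

An element of $\mathfrak d_{w,d}$ is an invariant function $\lambda([x],\phi,s)$ of a simplex, a homomorphism $\phi:L\to\mathbb F_p$ and a vector $s\in L_{\mathbb Q}$. It is polynomial in $s$. For a basis $x_1,\dots,x_d$ with $\phi(x_i)=a_i$, write
$$\lambda\Bigl([0,x_1,\dots,x_d],\phi,\sum s_ix_i\Bigr)=\sum_kc_{a,k}\,s_1^{k_1}\cdots s_d^{k_d}.$$
We identify $\lambda$ with
$$\sum_{a,k}c_{a,k}\,\operatorname{ad}_X^{k_1}(Y_{a_1})\cdots\operatorname{ad}_X^{k_d}(Y_{a_d}).$$
As in [G2], the bracket becomes the Ihara bracket, and (R1) says that this is a Lie polynomial. Relation (R2) says that the coefficients of the words $X^{k_1}Y_{a_1}\cdots X^{k_d}Y_{a_d}$ satisfy the shuffle relations in the pairs $(k_i,a_i-a_{i-1})$, where $a_0=0$.

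**Proposition 4.1.** *If $n\ge2$ and $\psi\in\mathfrak d_{n,n}$, then $(0,\psi)\in\mathfrak g_n$.*

*Proof.* The polynomial $\psi$ does not involve $X$. Relation (R0) gives $\psi^*=\psi$ and $\sum_a[\psi_a,Y_a]=0$. So (7) holds.

In $\mathfrak t_{4,p}$, put $s_a=t(a)^{23}$, $f_a=t(a)^{24}$ and $e_a=t(a)^{34}$. The $e_a$ and $f_a$ generate a free Lie algebra [EF, §2], and the defining relations give
$$[s_a,e_b]=[e_b,f_{a+b}],\qquad[s_a,f_{a+b}]=[f_{a+b},e_b].$$
So $\operatorname{ad}s_a$ is the derivation $t_a$ of §2.2, with indices in $\mathbb F_p$. Equation (6) asks that
$$\Pi=\psi(s+f)-\psi(s)+\psi(e)-\psi(e+f)$$
vanish. This element lies in the free Lie algebra on the $e_a$ and $f_a$.

We claim that
$$\psi(t)(e_0)=[e_0,\psi(e+f)-\psi(e)].$$
Both sides involve only words with both colours. Take such a word, with indices $b_0,\dots,b_n$. Evaluate (3) at the homomorphism $x_i-x_0\mapsto b_i-b_0$, and sum over the positions $j$ occupied by $e_0$. The result is the equality of the coefficients of this word, which proves the claim.

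Each $s_a+f_a$ commutes with $e_0$. Together with the claim, this gives $[\Pi,e_0]=0$. In a free Lie algebra, an element of weight at least two that commutes with a generator is zero. ∎

**Lemma 4.2.**

1. *The element $-1\in\Delta$ acts on $\bar{\mathfrak g}_{w,d}$ by $(-1)^{w-d}$.*
2. *We have $\bar{\mathfrak g}_{w,d}\subset\mathfrak d_{w,d}$ for $d\le4$.*
3. *We have $\dim(\mathfrak d_{w,1}/\bar{\mathfrak g}_{w,1})\le1$.*

*Proof.* Let $\bar\psi$ be the lowest-depth term of $\psi\in\mathfrak g_w$. The second equation of (7) shows that $\bar\psi(X,Y_i)-\bar\psi(-X,Y_{-i})$ commutes with $X$, so it vanishes. This proves part 1, and also the negation symmetry in (R0).

By Furusho [Fu], the mixed pentagon implies the regularized double shuffle relations. If $\bar\psi$ has depth at least two, the regularization terms vanish, and the lowest-depth parts of these relations are (R1) and (R2). Each of the two families implies a reversal symmetry. Together with negation, the two reversals give cyclic symmetry. Now (1) gives part 2.

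The depth-one parts of the $(p-1)/2$ motivic generators of weight $w$ are linearly independent ([DG, §6]; see also [G2, Theorem 2.1]). Since $\dim\mathfrak d_{w,1}\le(p+1)/2$, part 3 follows. ∎

## 5. Generators and relations of $\mathfrak d$

From now on $p\equiv1\pmod4$, and $\chi$ is the Legendre character, so $\chi(-1)=1$. A superscript $\chi$ denotes the $\chi$-eigenspace of $\Delta$. Write $V_d=N_0(\mathbb Z^d)$, the permutation module on $\mathbb F_p^d$.

**Lemma 5.1.** *For a fixed algebraic representation $\sigma$ of $SL_3$ and every $j$,*
$$\dim H^j(SL_3(\mathbb Z),\sigma\otimes V_3^\chi)=o(p^2).$$

*Proof.* The module $V_3^\chi$ is a summand of the permutation module on the set $(\mathbb F_p^3\setminus0)/\mathbb F_p^{\times2}$. This set has $2(p^2+p+1)$ elements. Each nontrivial element of $SL_3(\mathbb Z)$ fixes $O(p)$ of them, so these sets form a sofic approximation.

The $L^2$-Betti numbers of $SL_3(\mathbb Z)$ vanish [Bo]. For a sofic group, twisting by $\sigma$ multiplies them by $\dim\sigma$ [BJ]. The lemma now follows from Lück approximation for sofic approximations [Ja]. ∎

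**Proposition 5.2.** *We have*
$$\dim H_2(\mathfrak d)^\chi_{5,3}=o(p^2),\qquad
\dim H_1(\mathfrak d)^\chi_{5,5}\ge\dim H^6(SL_5(\mathbb Z),V_5^\chi)-O(p).$$

*Proof.* Let $d\le5$ and $N=N_{w-d}(\mathbb Z^d)$. Theorem C gives a $\Delta$-equivariant spectral sequence
$$E^1_{j,q}=H_q\bigl(GL_d(\mathbb Z),\Lambda^{d-j}C(\mathbb Z^d)\otimes N\bigr)\ \Longrightarrow\ H_{j+q}\bigl(GL_d(\mathbb Z),\mathrm{St}_d\otimes N\bigr).$$
By (8), $E^2_{j,0}$ is dual to $H_{d-j}(\mathfrak d)_{w,d}$. By Borel–Serre duality [BoS], the abutment in degree $i$ is a summand of $H^{d(d-1)/2-i}(SL_d(\mathbb Z),N)$.

For $(w,d)=(5,3)$, the term $E^2_{1,0}$ survives. So it is a subquotient of $H^2(SL_3(\mathbb Z),N)$, and Lemma 5.1 gives the first assertion.

Now take $w=d$, and put
$$h_q(d)=H_q\bigl(GL_d(\mathbb Z),C(\mathbb Z^d)\otimes V_d\bigr).$$
By Shapiro's lemma and the Künneth formula, $E^1_{j,q}$ is a summand of a sum of tensor products of $d-j$ factors $h_{q_i}(d_i)$, with $\sum d_i=d$ and $\sum q_i=q$.

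*Ranks one and two.* The modules $C(\mathbb Z)$ and $C(\mathbb Z^2)$ are induced from characters of finite groups; in rank two the group is the stabilizer of a Farey triangle. So $h_q(1)=h_q(2)=0$ for $q>0$. The spaces $h_0(1)$ and $h_0(2)$ are quotients of $V_1$ and $V_2$. Each character of $\Delta$ therefore occurs in them at most $2$ and $p+2$ times, respectively.

*Rank three.* For $q\ge1$, the term $h_q(3)=E^1_{2,q}$ survives, so it is a subquotient of $H^{1-q}(SL_3(\mathbb Z),V_3)$. Hence $\dim h_1(3)\le2$, and $h_q(3)=0$ for $q\ge2$.

*Rank four.* The only possible nonzero differential from $h_1(4)=E^1_{3,1}$ goes to $h_1(3)\otimes h_0(1)$, which has dimension $O(p)$. Its kernel is a subquotient of $H^2(SL_4(\mathbb Z),V_4)$.

The second cohomology of $SL_4(\mathbb Z)$ vanishes for unitary coefficients without invariant vectors [BS]. The invariants of $V_4$ have dimension two. So the kernel has bounded dimension, and $\dim h_1(4)=O(p)$.

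*Rank five.* The only possible nonzero terms of total degree four are $E^1_{4,0}$ and
$$E^1_{3,1}=\bigl(h_1(4)\otimes h_0(1)\bigr)\oplus\bigl(h_1(3)\otimes h_0(2)\bigr).$$
The $\chi$-part of the latter has dimension $O(p)$.

Finally, $GL_5(\mathbb Z)=SL_5(\mathbb Z)\times\{\pm1\}$, and $-1$ acts trivially on $\mathrm{St}_5\otimes V_5^\chi$. So the $\chi$-part of the abutment in degree four is all of $H^6(SL_5(\mathbb Z),V_5^\chi)$. This proves the second assertion. ∎

## 6. A lower bound for $H^6$

**Proposition 6.1.** *We have $\dim H^6(SL_5(\mathbb Z),V_5^\chi)\ge p^2/5760-o(p^2)$.*

We use the Lefschetz number method of Harder and Rohlfs. Put $\Gamma=SL_5(\mathbb Z)$. Let $V=V_5^\chi\otimes\mathbb C$, viewed as the functions on $\mathbb F_p^5$ with $f(tx)=\chi(t)f(x)$. The Fourier transform
$$\mathcal Ff(y)=p^{-5/2}\sum_xf(x)\,e^{2\pi i\,x\cdot y/p}$$
is an involution of $V$. It satisfies $\mathcal Fg=\theta(g)\mathcal F$ for $g\in GL_5(\mathbb F_p)$, where $\theta(g)=(g^T)^{-1}$. So $V$ is a module over $\Gamma\rtimes\langle\theta\rangle$. Put
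$$\mathcal L=\sum_i(-1)^i\operatorname{tr}\bigl(\theta\mid H^i(\Gamma,V)\bigr).$$

**Lemma 6.2.** *We have $\mathcal L=-p^2/1440+O(p)$.*

*Proof.* Apply K. Brown's Euler characteristic formula [KB, Ho] to the arithmetic group $\Gamma\rtimes\langle\theta\rangle$. Use coefficients in $V$ and in its twist by the sign character of $\langle\theta\rangle$, and subtract. This gives
$$\mathcal L=\sum_s\mathrm e(Z_\Gamma(s))\operatorname{tr}(s^{-1}\mid V).$$
Here $\mathrm e$ is the orbifold Euler characteristic. The element $s=B\theta$ runs over the $\Gamma$-conjugacy classes of finite order in $\Gamma\theta$. These classes form a finite set independent of $p$, and conjugation acts by $B\mapsto gBg^T$.

Let $r$ be the rank of the quadratic form $x^TBx$, which is equivalent to $x^TB^{-1}x$. Let $D$ be the discriminant of its nondegenerate part. For large $p$, the quadratic Gauss sum gives
$$\operatorname{tr}(s\mid V)=\frac{p^{-5/2}}{p-1}\sum_{t\ne0}\chi(t)\sum_xe^{2\pi i\,t\,x^TBx/p}
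=\begin{cases}\chi(D)\,p^{(5-r)/2},&r\text{ odd},\\0,&r\text{ even}.\end{cases}$$
These traces are real, so they equal those of $s^{-1}$. The classes with $r\ne1$ contribute $O(p)$.

If $r=1$, choose a basis in which $x^TBx=ax_5^2$. Then
$$B=\begin{pmatrix}J&b\\-b^T&a\end{pmatrix}$$
with $J$ alternating, and $1=\det B=a\operatorname{Pf}(J)^2$. So $a=1$ and $J$ is unimodular. A further change of basis makes $b=0$ and $J$ standard.

There is thus exactly one such class, and it has order four. Its trace is $p^2$ and its centralizer is $Sp_4(\mathbb Z)$. By [Ha], $\mathrm e(Sp_4(\mathbb Z))=\zeta(-1)\zeta(-3)=-1/1440$. ∎

**Lemma 6.3.** *We have $|\mathcal L|\le4\dim H^6(\Gamma,V)+o(p^2)$.*

*Proof.* The module $V$ is induced from the character $\chi$ of the stabilizer $\Gamma_0(p)$ of a line mod $p$. By Franke [Fr] and Franke–Schwermer [FS], its cohomology is the relative Lie algebra cohomology of automorphic forms on $GL_5$ of type $(K_0(p),\chi)$. It decomposes as
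$$H^*(\Gamma,V)=\bigoplus_\Phi H^*_\Phi$$
over cuspidal supports $\Phi=\{\pi_1,\dots,\pi_r\}$. Each $\pi_i$ is cuspidal on $GL_{n_i}$, not necessarily unitary, and $\sum n_i=5$. The infinitesimal characters of the $\pi_i$ partition $\{0,\pm1,\pm2\}$. So each $\pi_i$ is cohomological up to a twist [Cl, §3.5].

By Mackey's formula and the theory of newvectors, $\Phi$ can contribute only in the following case. One $\pi_i$ has conductor $p$ and nebentypus $\chi$, and the others have level one. The vectors of type $(K_0(p),\chi)$ in the finite part of the induced representation then form a line.

The space of automorphic forms with support $\Phi$ carries Franke's filtration [Fr, Theorem 14]. Its pieces are summands of representations induced from discrete representations of Levi subgroups, tensored with symmetric algebras. By the classification of the discrete spectrum [MW], the number of pieces is bounded. Only finitely many archimedean components occur. Thus $\dim H^*_\Phi$ is bounded independently of $p$ and $\Phi$.

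*Ramified factor of size at most three.* There are finitely many choices for the level-one factors. For the ramified factor there are $O(1)$ choices on $GL_1$ and $O(p)$ on $GL_2$. On $GL_3$ there are $o(p^2)$, by Lemma 5.1 and the injectivity of cuspidal cohomology. These supports contribute $o(p^2)$ in total.

*Supports that are not self-dual.* The involution $\theta$ conjugates the Hecke operator of $g$ into that of $\theta(g)$ at every prime other than $p$. Hecke eigenvalues determine $\Phi$ [JS], so $\theta H_\Phi^*=H^*_{\Phi^\vee}$. Only self-dual supports contribute to the trace.

Two cases remain. Their archimedean cohomology is given by [Cl, Lemme 3.14] and [BW, III.3.3].

*A cuspidal representation of $GL_5$.* If nonzero, its cohomology lies in degrees $6,7,8$, with dimensions $1,2,1$.

*A support $\{\pi,|\cdot|^j\}$ with $\pi$ cuspidal on $GL_4$.* Self-duality forces $j=0$, and $\pi$ is then unitary. The parabolic of type $(4,1)$ is not self-associate. So Franke's filtration has one piece: the representation induced from $\pi\boxtimes1$, tensored with the symmetric algebra in the inducing parameter.

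The cohomology of this piece is that of the Levi factor, shifted by half the dimension of the unipotent radical, which is $2$. The cohomology of $\pi$ has equal dimensions in degrees $4$ and $5$ and vanishes elsewhere. So $H_\Phi^*$ lies in degrees $6$ and $7$, with equal dimensions.

In both cases $\dim H^*_\Phi\le4\dim H^6_\Phi$. Summing over $\Phi$ proves the lemma. ∎

Lemmas 6.2 and 6.3 give Proposition 6.1.

## 7. Proofs of the main results

**Proof of Theorem A.** By Proposition 4.1, we have $\mathfrak d_{5,5}\subset\bar{\mathfrak g}_{5,5}\subset\mathfrak g_5$. By Lemma 4.2,
$$[\bar{\mathfrak g},\bar{\mathfrak g}]_{5,5}\subset[\mathfrak d,\mathfrak d]_{5,5}.$$
Propositions 5.2 and 6.1 therefore show that the image of $\mathfrak d_{5,5}^\chi$ in $H_1(\bar{\mathfrak g})_{5,5}$ has dimension at least $p^2/5760-o(p^2)$.

It remains to pass from $\bar{\mathfrak g}$ to $\mathfrak g$. In the spectral sequence of the depth filtration, the kernel of
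$$H_1(\bar{\mathfrak g})_{5,5}^\chi\longrightarrow H_1(\mathfrak g)_5\tag{9}$$
has dimension at most $\sum_{d=2}^4\dim H_2(\bar{\mathfrak g})^\chi_{5,d}$. The terms with $d=2$ and $d=4$ vanish by Lemma 4.2(1), since $\chi$ is even.

In bidegree $(5,3)$, the $2$-cycles of $\bar{\mathfrak g}$ are $2$-cycles of $\mathfrak d$. The boundaries come from the third exterior powers of the depth-one parts. Hence
$$\dim H_2(\bar{\mathfrak g})^\chi_{5,3}\le\dim H_2(\mathfrak d)^\chi_{5,3}+\dim\bigl(\Lambda^3\mathfrak d_{\bullet,1}/\Lambda^3\bar{\mathfrak g}_{\bullet,1}\bigr)^\chi_5.$$
The first term is $o(p^2)$ by Proposition 5.2. The second is $O(p)$. Indeed, one of the three factors lies in a space of bounded dimension by Lemma 4.2(3), and each character of $\Delta$ occurs at most twice in each $\mathfrak d_{w,1}$.

So the kernel of (9) has dimension $o(p^2)$, which proves the first assertion. The second follows because the image of $\mathfrak m_5$ in $H_1(\mathfrak g)$ has dimension at most $(p-1)/2$. ∎

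**Proof of Corollary B.** For part 1, exponentiate an element $(0,\psi)\in\mathfrak g_5\setminus\mathfrak m_5$.

For part 2, recall that the cyclotomic KZ associator is the period of a motivic path [DG]. It therefore lies in the image of the torsor of isomorphisms between the Betti and canonical fibre functors. This image is a closed $\mathbb Q$-subscheme of the scheme of cyclotomic associators, and it is proper by part 1. Its equations give the required relations. The double shuffle and distribution relations hold on the whole associator scheme [Fu, EF], so they add nothing.

For part 3, the space $\bar{\mathfrak g}_{5,5}$ satisfies the double shuffle and distribution relations. So it lies in Goncharov's diagonal dihedral Lie algebra. The $\ell$-adic Galois action factors through the motivic group, so the diagonal Galois Lie algebra has dimension at most $\dim(\mathfrak m\cap\bar{\mathfrak g}_{5,5})$ in weight five. By Theorem A, this is less than $\dim\bar{\mathfrak g}_{5,5}$. ∎

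## References

* [BJ] J. Boschheidgen, A. Jaikin-Zapirain, *Twisted $L^2$-Betti numbers of sofic groups*, arXiv:2201.03268.
* [Bo] A. Borel, *The $L^2$-cohomology of negatively curved Riemannian symmetric spaces*, Ann. Acad. Sci. Fenn. 10 (1985).
* [BoS] A. Borel, J.-P. Serre, *Corners and arithmetic groups*, Comment. Math. Helv. 48 (1973).
* [Br] F. Brown, *Mixed Tate motives over $\mathbb Z$*, Ann. of Math. 175 (2012).
* [BS] U. Bader, R. Sauer, *Higher Kazhdan property and unitary cohomology of arithmetic groups*, arXiv:2308.06517.
* [BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.
* [By] V. Bykovskii, *Generating elements of the annihilating ideal for modular symbols*, Funct. Anal. Appl. 37 (2003).
* [CG] D. Calaque, M. Gonzalez, *A moperadic approach to cyclotomic associators*, arXiv, 2020.
* [Cl] L. Clozel, *Motifs et formes automorphes*, in Automorphic forms, Shimura varieties, and $L$-functions I, 1990.
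* [CP] T. Church, A. Putman, *The codimension-one cohomology of $SL_n\mathbb Z$*, Geom. Topol. 21 (2017).
* [DG] P. Deligne, A. Goncharov, *Groupes fondamentaux motiviques de Tate mixte*, Ann. Sci. ENS 38 (2005).
* [EF] B. Enriquez, H. Furusho, *Mixed pentagon, octagon and Broadhurst duality equation*, arXiv:1103.1188.
* [En] B. Enriquez, *Quasi-reflection algebras and cyclotomic associators*, Selecta Math. 13 (2008).
* [Fr] J. Franke, *Harmonic analysis in weighted $L_2$-spaces*, Ann. Sci. ENS 31 (1998).
* [FS] J. Franke, J. Schwermer, *A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups*, Math. Ann. 311 (1998).
* [Fu] H. Furusho, *Geometric interpretation of double shuffle relation for multiple $L$-values*, arXiv:1012.4911.
* [G1] A. Goncharov, *Multiple polylogarithms, cyclotomy and modular complexes*, Math. Res. Lett. 5 (1998).
* [G2] A. Goncharov, *The dihedral Lie algebras and Galois symmetries of $\pi_1^{(l)}(\mathbb P^1-(\{0,\infty\}\cup\mu_N))$*, Duke Math. J. 110 (2001); numbering as in arXiv:math/0009121.
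* [G3] A. Goncharov, *Motivic fundamental group of $\mathbb G_m-\mu_N$ and modular manifolds*, arXiv:1910.10321.
* [Ha] G. Harder, *A Gauss–Bonnet formula for discrete arithmetically defined groups*, Ann. Sci. ENS 4 (1971).
* [Hi] M. Hirose, *The cyclotomic Grothendieck–Teichmüller group and the motivic Galois group*, arXiv:2301.04064.
* [Ho] I. Horozov, *Euler characteristics of arithmetic groups*, Math. Res. Lett. 12 (2005).
* [Ja] A. Jaikin-Zapirain, *The base change in the Atiyah and the Lück approximation conjectures*, Geom. Funct. Anal. 29 (2019).
* [JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic forms II*, Amer. J. Math. 103 (1981).
* [KB] K. S. Brown, *Complete Euler characteristics and fixed-point theory*, J. Pure Appl. Algebra 24 (1982).
* [MW] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de $GL(n)$*, Ann. Sci. ENS 22 (1989).
* [OA] OpenAI, *The Deligne–Drinfeld conjecture*, preprint, September 2026.
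* [Wi] T. Willwacher, *The Deligne–Drinfeld conjecture after OpenAI*, arXiv:2610.15592.
* [Zh] J. Zhao, *Standard relations of multiple polylogarithm values at roots of unity*, arXiv:0707.1459.
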